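# An explicit formula for the Novikov–Veselov equation, and generic finite-time blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Cauchy problem for the Novikov–Veselov equation, at every real energy $E$ and for arbitrary smooth Sobolev data, by a Fredholm Pfaffian built directly from the initial datum. The solution exists exactly until this Pfaffian vanishes. We deduce that the solution is global if $-\Delta+v_0\ge E$, and that an open dense set of all other data blows up in finite time. In particular, for $E\ge0$ blow-up is generic in $H^s(\mathbb R^2)$. At zero energy, small data $\varepsilon q$ with $\int q<0$ blow up at time $\exp\big((6\pi+o(1))/(\varepsilon|\int q|)\big)$.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$. The Novikov–Veselov equation at energy $E\in\mathbb R$ is
$$
\partial_tv=4\operatorname{Re}\big(4\partial^3v+\partial(vw)-E\partial w\big),\qquad w=-3\bar\partial^{-1}\partial v,\qquad v(0)=v_0, \tag{NV}
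$$
with $v$ real. Throughout, $s\ge4$ is an integer and $H^s$ is the real Sobolev space. Each $v_0\in H^s$ has a maximal solution $v\in C((T_-,T_+);H^s)$. We write $e^{tP}$ for the linear flow.

### Previous results

Local well-posedness is due to Angelopoulos [1] and Kazeykina–Muñoz [10]. Chapouto, Correia and Ramos [3] extended it to all Sobolev exponents above $-1$.

For $E\neq0$, global solutions have been obtained by inverse scattering. This requires localized data with nonsingular scattering data, for instance data small in a weighted norm [6, 7]. Kazeykina and Novikov [11] began the study of large times by proving $O(t^{-1}\log t)$ decay for a family of transparent potentials at $E>0$. Kazeykina [8] treated nonsingular scattering data at $E<0$.

For $E=0$, global existence under the condition $-\Delta+v_0\ge0$ was established in increasing generality by Perry [15], Music–Perry [12] and Nachman–Perry–Tataru [14]. The last paper works in the critical space $\dot H^{-1}+L^1$.

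Much less is known for other data. To my knowledge, blow-up has been proved only for explicit examples at $E=0$, namely the rational solutions of Taimanov–Tsarev [18] and their variants [10]. At $E\ne0$ it has been observed numerically [9]. Croke et al. [4] conjectured that at $E=0$ the condition $-\Delta+v_0\geq0$ separates global existence from possible blow-up. Music and Perry [12] call the treatment of data violating this condition the most significant problem left in zero-energy inverse scattering. The obstacle is that the scattering data can be singular along curves.

### New results

In Section 3 we write down a real $2\times2$ matrix kernel $K_t(y,y')$, $t>0$, which depends on $E$ but not on the data. Set
$$
\tau(x,t)=\det{}_2\big(I+K_t\,v_0(\cdot+x)\big)^{1/2}.
$$
We show that this determinant is the square of an entire function of $v_0\in L^2$, a Fredholm Pfaffian. The root meant is that function, normalized to be $1$ at $v_0=0$. Thus $\tau$ is real and continuous on $\mathbb R^2\times(0,\infty)$, and it may change sign.

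**Theorem 1 (explicit formula).** Let $E\in\mathbb R$ and $v_0\in H^s$. For $0<t<T_+$ we have $\tau(\cdot,t)>0$ and
$$
v(t)=e^{tP}v_0-2\Delta\log\tau(\cdot,t). \tag{1.1}
$$
If $T_+<\infty$, then $\tau(\cdot,T_+)$ has a zero, and $\inf\operatorname{spec}(-\Delta+v(t))\to-\infty$ as $t\uparrow T_+$.

Let $\mathcal P_E=\{v_0\in H^s:-\Delta+v_0\ge E\}$. This set is closed, and it is empty for $E>0$.

**Theorem 2 (global existence versus blow-up).** Let $E\in\mathbb R$.

1. If $v_0\in\mathcal P_E$, the solution is global.
2. There is a dense open subset $\mathcal B_E$ of $H^s\setminus\mathcal P_E$ on which both $T_+$ and $T_-$ are finite.
3. If $E\ge0$, then $\mathcal B_E$ is open and dense in $H^s$.
4. If $E\le0$, every real $v_0\in C_c^\infty\setminus\mathcal P_E$ is a limit in $C_c^\infty$ of elements of $\mathcal B_E$.

So at every energy there is stable blow-up from compactly supported smooth data. At positive energy the data of all global solutions, including the Grinevich–Zakharov lumps and the transparent Schwartz potentials of [11], form a nowhere dense subset of $H^s$. This is consistent with the small-data theory, which uses weighted norms.

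Part 1 overlaps with the results cited above. What is new there is that no decay beyond $H^s$ is needed. In part 2, "dense open" cannot be replaced by "all" when $E\ge0$, because global rational solutions exist outside $\mathcal P_E$ [6, 10]. I do not know whether exceptions exist for $E<0$.

Blow-up comes from the large-time behaviour of $\tau$. Let $G_k$ be Faddeev's Green function (2.5), and let $D(k;v)=\det_2(I+G_kv)$. This function is real. Its zeros are the exceptional points of scattering theory.

**Theorem 3 (blow-up criterion).** Let $v_0\in C_c^\infty$ be real and let $|k|^2>|E|$. Then
$$
\lim_{t\to\infty}\tau(t\,c(k),t)=D(k;v_0),\qquad c(k)=-6\Big(k^2+\frac{E^2}{\bar k^2}-E\frac{\bar k^2}{k^2}\Big).
$$
If $D(k;v_0)<0$ for one such $k$, then $T_\pm$ are finite for all data in an $H^s$ neighbourhood of $v_0$.

**Theorem 4 (small data).** Let $E=0$, let $q\in C_c^\infty$ be real with $\int q<0$, and let $v_0=\varepsilon q$. Then $T_+<\infty$ for small $\varepsilon>0$, and
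$$
\lim_{\varepsilon\downarrow0}\varepsilon\log T_+=\frac{6\pi}{|\int q|}.
$$

### Related ideas

Formulas that bypass scattering data were found by Gérard for Benjamin–Ono [5] and by Quastel and Rodriguez for KP-II [16]. The latter has the same shape as (1.1), and Proposition 5.1 below is an analogue of the transport identity behind their "restart identity". Their determinant is an expectation and is always positive, whereas our results rest on changes of sign.

Pfaffians and the factor $(l-k)/(l+k)$ are familiar from Moutard transformations [2]. The phase $\theta$ and the velocity $c(k)$ are those of [11] in another normalization. Lemma 7.2 adapts known $\bar\partial$ arguments [7, 13].

## 2. Preliminaries

### The equation

Put
$$
L_0=-\Delta-E,\quad A=8(\partial^3+\bar\partial^3),\quad W=2w\partial+2\bar w\bar\partial,\quad Bv=2(\partial w+\bar\partial\bar w)=-3A\Delta^{-1}v.
$$
Then (NV) reads $v_t=Pv+Q(v)$, where $P=A-EB$ and $Q(v)=Wv+vBv$. The multipliers $A,B,P$ have odd imaginary symbols, and
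$$
\int Q(v)f=-\int v\,Wf. \tag{2.1}
$$
If $v(x,t)$ is a solution, so is $v(-x,-t)$.

By the local theory [1, 10], $T_+<\infty$ forces $\|v(t)\|_{H^s}$ to be unbounded as $t\uparrow T_+$. We also have the usual energy estimate
$$
\frac d{dt}\|v\|_{H^s}^2\lesssim(\|\nabla v\|_\infty+\|\nabla w\|_\infty)\|v\|_{H^s}^2\lesssim\|v\|_{W^{2,\infty}}\|v\|_{H^s}^2. \tag{2.2}
$$
Indeed, for $u=\partial_x^\alpha v$ the top-order terms are $\int uWu=-\frac12\int(Bv)u^2$ and $\int uvBu=\frac12\int u[v,B]u$. Calderón's commutator estimate handles the second, and Gagliardo–Nirenberg handles the remaining terms. The last inequality follows by a Littlewood–Paley decomposition.

We use Manakov's triple in the following weak form.

**Lemma 2.1.** For $v\in H^4$ and $f,g\in H^3$,
$$
\int (Pv)fg+v\big((Af)g+fAg\big)+(Wf)(L_0g)+(L_0f)(Wg)=0. \tag{2.3}
$$
Consequently the flow preserves $\mathcal P_E$.

*Proof.* Integration by parts gives
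$$
\int (Av)fg+v\big((Af)g+fAg\big)=24\int v_zf_zg_z+v_{\bar z}f_{\bar z}g_{\bar z}.
$$
For $W_b=2b\partial+2\bar b\bar\partial$ it also gives
$$
\int (W_bf)(L_0g)+(L_0f)(W_bg)=\int 8b_{\bar z}f_zg_z+8\bar b_zf_{\bar z}g_{\bar z}+2E(b_z+\bar b_{\bar z})fg. \tag{2.4}
$$
Take $b=w$, use $w_{\bar z}=-3v_z$, and add. This proves (2.3).

The linear equation $\psi_t=(A+W)\psi$ is well posed in $H^3$ in both time directions, since $A$ is skew and $W$ is a real vector field with $H^4$ coefficients. By (2.1), (2.3) and $\int (L_0\psi)A\psi=0$, it conserves $\int\psi(L_0+v)\psi$. ∎

### Faddeev's Green function

For $k\ne0$ let
$$
\theta(k;y,t)=\tfrac12\Big(ky-\frac{E\bar y}k\Big)-t\Big(k^3-\frac{E^3}{k^3}\Big).
$$
Then $L_0e^\theta=0$ and $\partial_te^\theta=-Ae^\theta$. The phase is odd in $k$. If $E\ne0$, then $\theta(k^*)=\overline{\theta(k)}$, where $k^*=-E/\bar k$.

For $z\neq0$ define
$$
G_k(z)=\frac1{2\pi}\operatorname{Re}\int_k^\infty e^{\theta(l;z,0)}\frac{dl}l, \tag{2.5}
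$$
along a path in $\mathbb C\setminus\{0\}$ that ends on the ray $lz<0$. The residue at $0$ is real, so the path does not matter. We have
$$
G_k(-z)=G_{-k}(z),\qquad d_kG_k(z)=-\frac1{2\pi}\operatorname{Re}\Big(e^{\theta(k;z,0)}\frac{dk}k\Big). \tag{2.6}
$$

Away from $z=0$ we have $L_0G_k=0$. The expansion of the exponential integral gives
$$
G_k(z)=-\frac1{2\pi}\log|kz|+c_0+o(1)\qquad(z\to0), \tag{2.7}
$$
with an absolute constant $c_0$. For $E=0$ the error is $O(|kz|e^{|kz|})$ for all $k,z$. Let $\Gamma$ be the real radial fundamental solution of $L_0$ with $\Gamma(z)=-\frac1{2\pi}\log|z|+o(1)$ at $0$. Then $G_k-\Gamma$ is a smooth solution of $L_0u=0$.

If $|E|\le(1-\delta)|k|^2$, then
$$
|G_k(z)|\lesssim_\delta|kz|^{-1/2}\,|e^{\theta(k;z,0)}|. \tag{2.8}
$$
To see this, note that $\operatorname{Re}\theta(l;z,0)=\frac12(1-E|l|^{-2})\operatorname{Re}(lz)$. Integrate along the shorter arc of $|l|=|k|$ to the ray $lz<0$, and then along the ray. After an angle $\alpha$ on the arc, $\operatorname{Re}\theta$ has dropped by at least $\frac\delta2|kz|(1-\cos\alpha)$. On the ray it drops by at least a further $\frac\delta2|z|(|l|-|k|)$. Each piece gives (2.8).

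### Square roots of determinants

For a Hilbert–Schmidt operator $T$, the determinant $\det_2(I+T)$ is continuous in $T$, vanishes exactly when $I+T$ is not invertible, and has modulus at most $\exp(\frac12\|T\|_{HS}^2)$ [17].

**Lemma 2.2.** Let $T=XY$ on an $L^2$ space, with $X$ Hilbert–Schmidt, $Y$ bounded, $X^{\mathsf T}=-X$ and $Y^{\mathsf T}=-Y$. Then the germ
$$
\exp\Big(\frac12\sum_{n\ge2}\frac{(-1)^{n-1}}n\zeta^n\operatorname{tr}T^n\Big) \tag{2.9}
$$
extends to an entire function of $\zeta$ whose square is $\det_2(I+\zeta T)$.

*Proof.* For finite matrices, $\det(I+\zeta XY)$ is the determinant of the skew matrix $\begin{pmatrix}\zeta X&I\\-I&Y\end{pmatrix}$. It is therefore the square of a polynomial in $\zeta$. Passing to $\det_2$ multiplies it by $e^{-\zeta\operatorname{tr}XY}$. In general, compress $X$ by real finite-rank orthogonal projections and apply Montel's theorem. ∎

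The function (2.9) depends only on the traces. By the same compactness argument, such functions converge if their traces are those of a sequence of operators converging in Hilbert–Schmidt norm.

## 3. The kernel

Call a smooth real function $\chi$ on the $k$-plane a *cutoff* if:

- $\chi$ and $\nabla\chi$ are bounded;
- $\operatorname{supp}\nabla\chi\subset\{|k|^2>|E|\}$;
- outside a bounded set, $\operatorname{supp}\nabla\chi\subset\{\operatorname{Re}k^3\ge\delta|k|^3\}$ for some $\delta>0$.

Near infinity, a cutoff is constant on each of the three sectors $\operatorname{Re}k^3\le0$. Its *class* is this triple of values modulo constants. The classes form a two-dimensional real vector space. Put
$$
\check\eta(k)=\eta(-k),\qquad\langle\chi,\eta\rangle=\int d\chi\wedge d\check\eta,\qquad m_\chi(k;y)=e^{\theta(k;y,t)}\,\frac{\bar\partial\chi(k)}k.
$$
The form $d\chi\wedge d\check\eta$ has compact support. For $t>0$, the function $m_\chi$ decays like $e^{-c|k|^3}$. For $y\ne y'$ define
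$$
\begin{aligned}
\Omega_t(\chi,\eta;y,y')={}&\int G_k(y-y')\,d\chi\wedge d\check\eta\\
&-\frac1{2\pi^2}\operatorname{Im}\iint m_\chi(k;y)\Big[\frac{l-k}{l+k}\,m_\eta(l;y')+\frac{k\bar l+E}{k\bar l-E}\,\overline{m_\eta(l;y')}\Big]d^2k\,d^2l.
\end{aligned} \tag{3.1}
$$
The integrals converge absolutely. Each term changes sign when $(\chi,y)$ and $(\eta,y')$ are exchanged; for the first term use (2.6).

**Lemma 3.1.** $\Omega_t(\chi,\eta;y,y')$ and $\langle\chi,\eta\rangle$ depend only on the classes of $\chi$ and $\eta$.

*Proof.* Let $f(k)$ be $\frac1{2\pi}$ times the $l$-integral of the square bracket in (3.1). Then $\Omega_t=\int d\chi\wedge\beta$, where
$$
\beta=G_k(y-y')\,d\check\eta+\frac1{2\pi}\operatorname{Re}\Big(e^{\theta(k;y,t)}f(k)\frac{dk}k\Big).
$$
Since $\frac{l-k}{l(l+k)}=\frac2{l+k}-\frac1l$, we have $\bar\partial f=-e^{\theta(-k;y',t)}\bar\partial\check\eta$ on $|k|^2>|E|$. Together with (2.6), this gives $d\beta=0$ there.

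Next, $\beta$ has zero period around the disc $|k|^2\le|E|$. For $E=0$ this holds because $f(0)$ is real. For $E\ne0$, replacing $k$ by $k^*$ turns each fraction in (3.1) into the conjugate of the other, so $f(k^*)=\overline{f(k)}$. On the circle $|k|^2=|E|$ we have $k^*=\pm k$. Hence $e^\theta f$ has real mean on that circle, and $\operatorname{Re}\oint e^\theta f\,dk/k=0$.

If $\chi$ has class zero, subtract a constant so that its three values vanish. Then $\chi\beta$ decays rapidly, and $\chi$ is constant near the disc. Stokes' theorem gives $\Omega_t=0$. Skew-symmetry gives the same for $\eta$. Finally, $\langle\chi,\eta\rangle$ is the coefficient of $\Gamma(y-y')$ in the singularity of $\Omega_t$. ∎

Cutoffs can be made from curves. Let $\gamma$ be a curve in $|k|^2>|E|$ that tends to infinity at both ends within $\operatorname{Re}k^3\ge\delta|k|^3$. Take a locally constant function on its complement that jumps by one across $\gamma$, and mollify it at a small scale. For two such cutoffs, $\langle\chi_\gamma,\chi_{\gamma'}\rangle$ is, up to sign, the intersection number of $\gamma$ and $-\gamma'$.

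A *frame* is a pair of cutoffs with $\langle\chi_1,\chi_2\rangle=1$. Lemma 4.1 below exhibits frames. Fix one and set
$$
K_t(y,y')=\big(\Omega_t(\chi_i,\chi_j;y,y')\big)_{i,j}\,J^{-1},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \tag{3.2}
$$
Directly from (3.1),
$$
K_t=\Gamma(y-y')I+R_t,\qquad L_{0,y}R_t=L_{0,y'}R_t=0,\qquad\partial_tR_t=-(A_y+A_{y'})R_t, \tag{3.3}
$$
with $R_t(y,y')$ smooth. Here we used that $A_y+A_{y'}$ annihilates functions of $y-y'$.

We may also use a different frame at each point. By Lemma 3.1, this replaces $K_t(y,y')$ by
$$
M(y)K_t(y,y')M(y')^{-1},\qquad M(y)\in SL_2(\mathbb R).
$$
The traces
$$
T_n(t,v)=\int v(y_1)\cdots v(y_n)\operatorname{tr}\big(K_t(y_1,y_2)\cdots K_t(y_n,y_1)\big)\,dy_1\cdots dy_n,\qquad n\ge2,
$$
are unchanged. We use a fixed frame for identities and a moving frame for estimates.

Finally, the substitution $k\mapsto t^{1/3}k$ gives the scaling law
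$$
K_t^E(y,y')=K_1^{Et^{2/3}}(t^{-1/3}y,t^{-1/3}y'). \tag{3.4}
$$

## 4. Estimates for the kernel

Let $a(k)=|\nabla\chi(k)e^{\theta(k;y,t)}|$ and $a'(l)=|\nabla\eta(l)e^{\theta(l;y',t)}|$. Suppose that $|E|\le(1-\delta)|k|^2$ on both supports. By (2.8),
$$
|\Omega_t|\lesssim_\delta\iint a(k)a'(l)\Big(\frac1{|kl|}+\frac1{|kl|^{1/2}|k+l|}\Big)d^2k\,d^2l+\int\frac{a(k)a'(-k)}{|k(y-y')|^{1/2}}\,d^2k. \tag{4.1}
$$
The double integral here bounds the double integral in (3.1).

In the next two lemmas $t=1$ and $|E|\le E_0$. Constants may depend on $E_0$.

**Lemma 4.1.** There is $r_*\ge1$ such that each $p\in\mathbb C$ with $|p|\ge r_*$ has a frame $(\chi_p^+,\chi_p^-)$ with the following properties. On $\operatorname{supp}\nabla\chi_p^\pm$ we have $|k|\gtrsim|p|$ and $|k|^2\ge2E_0+1$. For every $C_1$ and all $y$ with $|y-6p^2|\le C_1/|p|$,
$$
|\nabla\chi_p^\pm(k)\,e^{\theta(k;y,1)}|\lesssim_{C_1}|p|^{1/2}e^{-c|p||k\mp p|^2}. \tag{4.2}
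$$

*Proof.* Put $H(u)=(u-1)^2(u+2)$ and $\omega=p^3/|p|^3$. Then
$$
\theta(k;6p^2,1)=2p^3-p^3H(k/p)-3E\bar p^2/k+E^3/k^3.
$$

From $u=1$, follow in both directions the curve on which $\omega H$ increases from $0$ to $+\infty$. If it meets the other critical point $-1$, continue along either increasing branch. If it meets $0$, make a small detour. The resulting curve $\gamma_\omega$ stays away from $0$ and $-2$, so on it
$$
\operatorname{Re}\,\omega H(u)\ge c|u-1|^2(1+|u|).
$$
The same curve works for nearby $\omega$. By compactness, finitely many curves suffice and the constants are uniform.

Since $H'(u)=3(u^2-1)$, on the $|p|^{-3/2}$-neighbourhood of $\gamma_\omega$ we still have $\operatorname{Re}\,p^3H(u)\ge c'|p|^3|u-1|^2-C$. Let $\chi_p$ be the cutoff of the curve $p\gamma_\omega$, mollified at scale $|p|^{-1/2}$. The support conditions hold if $r_*$ is large.

On $\operatorname{supp}\nabla\chi_p$, the terms of $\theta$ containing $E$ differ from their values at $p$ by $O(1+|k-p|)$. Replacing $6p^2$ by $y$ changes $\theta$ by $O(C_1|k|/|p|)$. The Gaussian absorbs both errors. Hence (4.2) holds for
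$$
\chi_p^\pm=e^{\mp\operatorname{Re}\theta(p;6p^2,1)}\chi_{\pm p}.
$$

The function $\operatorname{Re}\,\omega H$ has opposite signs on $\gamma_\omega\setminus\{1\}$ and $\gamma_{-\omega}\setminus\{1\}$. These curves therefore meet only at the saddle $u=1$, where they cross. Thus $\langle\chi_p^+,\chi_p^-\rangle=\pm1$, and we adjust a sign. ∎

Let $p(y)$ be a square root of $y/6$ if $|y|\ge6r_*^2$, and let $p(y)=r_*$ otherwise. The *moving frame* at $y$ is $\chi_{p(y)}^\pm$, with all choices made measurably.

**Lemma 4.2.** In the moving frame,
$$
|K_1(y,y')|\lesssim\langle y\rangle^{-3/4}\langle y'\rangle^{-3/4}+\langle y\rangle^{-1/16}\,\nu(y-y'),\qquad\nu(z)=|z|^{-1/2}\langle z\rangle^{-3/4}. \tag{4.3}
$$
For bounded $y'$ and $|y|\to\infty$,
$$
K_1(y,y')=O(|y|^{-3/4}),\qquad\nabla_yK_1(y,y')=O(|y|^{-1/4}), \tag{4.4}
$$
where the frame is held fixed when differentiating. The same bounds hold for $K_1(y',y)$.

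*Proof.* Consider one matrix entry. Let $p=\pm p(y)$ and $p'=\pm p(y')$ be the centres of its two Gaussians (4.2). Put
$$
p_+=\max(|p|,|p'|),\qquad p_-=\min(|p|,|p'|),\qquad d=|p+p'|.
$$
The Gaussians have masses $O(|p|^{-1/2})$ and $O(|p'|^{-1/2})$. Their convolution is a Gaussian centred at $p+p'$, of width comparable to $p_-^{-1/2}$. So (4.1) gives
$$
|\Omega_1|\lesssim(p_+p_-)^{-3/2}+\frac{\min(d^{-1},p_-^{1/2})}{p_+p_-}+\frac{e^{-cp_-d^2}}{(p_+|y-y'|)^{1/2}}. \tag{4.5}
$$
Also $|p|\asymp\langle y\rangle^{1/2}$, $d\ge p_+-p_-$, and $\langle y-y'\rangle\lesssim1+p_+d\lesssim p_+^2$.

Suppose $p_+\ge2p_-$. Then the second term of (4.5) is bounded by a multiple of the first, and the third by $e^{-c'p_+^2}|y-y'|^{-1/2}$.

Suppose $p_+\le2p_-$. Then the second term is
$$
\lesssim p_+^{-1}\langle y-y'\rangle^{-1}\lesssim p_+^{-1/2}\langle y-y'\rangle^{-5/4}.
$$
Moreover $e^{-cp_-d^2}\lesssim(p_+^{1/2}/\langle y-y'\rangle)^{3/4}$, so the third term is $\lesssim p_+^{-1/8}\nu(y-y')$. This proves (4.3).

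By (4.2), the first bound in (4.4) holds on the whole disc of radius $1/|p(y)|$ about $y$, in the frame of $y$. Interior estimates for $L_0$ give the second bound. Skew-symmetry exchanges the variables. ∎

We can now define $\tau$. For complex $v\in C_c$ and a fixed frame, $K_tv=(\Omega_t)(J^{-1}v)$ on $L^2(\operatorname{supp}v;\mathbb C^2)$ satisfies the hypotheses of Lemma 2.2. Let $\tau_t(v)$ be the value of (2.9) at $\zeta=1$.

**Proposition 4.3.** $\tau_t$ extends to an entire function on $L^2(\mathbb R^2;\mathbb C)$. It is real on real $v$ and jointly continuous in $(t,v)$. For $0<t\le T$,
$$
|\tau_t(v)|\le\exp\big(C_T\,t^{2/3}\|v\|_2\,\|\langle y\rangle^{-1/8}v\|_2\big). \tag{4.6}
$$
Moreover, $\tau_t(v)\to1$ whenever the exponent in (4.6) tends to zero.

*Proof.* Both $\nu$ and $\langle y\rangle^{-11/8}$ lie in $L^2$. Hence (4.3), Young's inequality and (3.4) give, in the rescaled moving frame,
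$$
\iint|v_1(y)|\,|K_t(y,y')|^2\,|v_2(y')|\,dy\,dy'\lesssim_Tt^{2/3}\|\langle y\rangle^{-1/8}v_1\|_2\|v_2\|_2.
$$
Thus each $T_n$ comes from a bounded $n$-linear form on $L^2$, given by an absolutely convergent integral. The operator $|v|^{1/2}K_t\,v|v|^{-1/2}$ has traces $T_n$, so the determinant bound gives (4.6) on $C_c$.

Cauchy's estimates for the homogeneous terms of $\tau_t$ now extend it to $L^2$. They also bound all its derivatives on bounded sets, uniformly for $t\le T$. Continuity in $t$ is clear on $C_c$ and extends by density. The last claim is Schwarz's lemma applied to $\zeta\mapsto\tau_t(\zeta v)-1$. ∎

The function in Theorem 1 is $\tau(x,t)=\tau_t(v_0(\cdot+x))$.

The linear flow appears on the diagonal of the kernel. Put $\rho_t(y)=\operatorname{tr}R_t(y,y)$, which does not depend on the frame.

**Lemma 4.4.** We have $\rho_t(y)=-\frac1{2\pi}\log|y|+C(t)+\tilde\rho_t(y)$, where for $0<t\le T$
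$$
|\tilde\rho_t(y)|\lesssim_Tt^{1/4}|y|^{-3/4},\qquad\widehat{\tilde\rho_t}(\xi)=\frac{e^{-tP(\xi)}-1}{|\xi|^2}.
$$

*Proof.* First let $t=1$ and use the moving frame, with $p=p(y)$. By skew-symmetry, $\rho_1(y)$ is twice the diagonal value of $\Omega_1(\chi_p^+,\chi_p^-)-\Gamma$. By the first two terms of (4.5), the double integral in (3.1) contributes $O(|p|^{-3/2})$.

The measure $d\chi_p^+\wedge d\check\chi_p^-$ has integral $1$ and density $O(|p|e^{-c|p||k-p|^2})$. On its support, $|\log|k/p||\lesssim|k-p|/|p|$. So (2.7) gives
$$
\rho_1(y)=-\tfrac1\pi\log|p|+2c_0+O(|p|^{-3/2}).
$$
This proves the pointwise bound for $t=1$, and (3.4) gives it for $t\le T$.

Let $f,g$ solve $L_0f=0$ and $f_t=-Af$. Then
$$
(\partial_t+A)(fg)=24\partial(f_zg_z)+24\bar\partial(f_{\bar z}g_{\bar z}),\qquad\bar\partial(f_zg_z)=-\tfrac E4\partial(fg),
$$
and similarly with $z$ and $\bar z$ exchanged. Hence $\Delta(\partial_t+A)(fg)+3EA(fg)=0$.

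In a fixed frame, $\rho_t$ is a constant plus a superposition of such products, so it satisfies the same equation. Therefore $e^{tP(\xi)}\hat\rho_t$ is independent of $t$ on $\xi\ne0$. Letting $t\to0$ shows that it equals $|\xi|^{-2}$ there.

This proves the formula for $\widehat{\tilde\rho_t}$ off the origin. Its right side lies in $L^{3/2}$. The difference of the two sides is thus the transform of a polynomial lying in $L^1+L^3$, and so it vanishes. ∎

## 5. The explicit formula and global existence

For $v\in H^4$ put
$$
\ell_t(v)=\int Q(v)\tilde\rho_t+\frac1{2\pi}\int v\,W\log|y|.
$$
Both $Q(v)$ and $vw$ lie in $L^1\cap L^\infty$. So $\ell_t(v)$ is continuous in $(t,v)$, and bounded when $t\le T$ and $v$ is bounded in $H^4$. For $v\in C_c^\infty$ it equals $\int Q(v)\rho_t$. Since the symbol of $P$ is odd, Lemma 4.4 gives
$$
\Delta_x\,\ell_t(v(\cdot+x))=-\big(e^{tP}Q(v)\big)(x). \tag{5.1}
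$$

Below, $d$ denotes the derivative with respect to $v$.

**Proposition 5.1.** For $v\in H^4$ and $t>0$,
$$
\partial_t\tau_t(v)=d\tau_t(v)[Pv+Q(v)]+\tfrac12\ell_t(v)\,\tau_t(v). \tag{5.2}
$$

*Proof.* After integration over a compact time interval, both sides are continuous in $v\in H^4$. They are also entire in a scalar multiplying $v$. So we may assume that $v\in C_c^\infty$ is small. Then $2\log\tau_t=\sum_{n\ge2}(-1)^{n-1}T_n/n$, and the series may be differentiated termwise. Put
$$
S_n=\tfrac1n\big(dT_n[Pv]-\partial_tT_n\big).
$$
We claim that
$$
S_2=\int Q(v)\rho_t,\qquad S_n=\frac1{n-1}\,dT_{n-1}[Q(v)]\quad(n\ge3). \tag{5.3}
$$
Given (5.3), the alternating sum telescopes, and (5.2) follows.

*Regularization.* Let $\delta_\epsilon\ge0$ be a radial mollifier supported in $|z|\le\epsilon$. Normalize it to have integral $1$ against the radial solution of $L_0u=0$ with $u(0)=1$. By the mean value property, $\Gamma^\epsilon=\Gamma*\delta_\epsilon$ equals $\Gamma$ for $|z|>\epsilon$. The smooth kernel $K^\epsilon=\Gamma^\epsilon I+R_t$ satisfies
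$$
L_{0,y}K^\epsilon=L_{0,y'}K^\epsilon=\delta_\epsilon(y-y')I,\qquad\partial_tK^\epsilon=-(A_y+A_{y'})K^\epsilon.
$$

Define $S_n^\epsilon$ using $K^\epsilon$. Then $S_n^\epsilon\to S_n$ by dominated convergence, since $\partial_tK^\epsilon=\partial_tR_t$. By cyclic symmetry,
$$
S_n^\epsilon=\int v(y_2)\cdots v(y_n)\operatorname{tr}\big(Z^\epsilon(y_n,y_2)K^\epsilon(y_2,y_3)\cdots K^\epsilon(y_{n-1},y_n)\big),
$$
where
$$
Z^\epsilon(y,y')=\int(Pv)fg+v\big((Af)g+fAg\big),\qquad f=K^\epsilon(y,\cdot),\quad g=K^\epsilon(\cdot,y').
$$

*Use of Lemma 2.1.* Identity (2.3) holds for these matrix functions $f,g$. To justify this, apply (2.4) with $b=\vartheta(\cdot/r)w$, where $\vartheta\in C_c^\infty$ equals $1$ near $0$. The products $fg$, $f_zg_z$ and $f_{\bar z}g_{\bar z}$ do not depend on the frame at the integration variable $z$. By (4.4) they are $O(|z|^{-1/2})$. Since $w=O(|z|^{-2})$ and $\nabla w=O(|z|^{-3})$, the cutoff error is $O(r^{-1/2})$. Letting $r\to\infty$, we obtain
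$$
Z^\epsilon(y,y')=-\int\big[W_zK^\epsilon(y,z)\,\delta_\epsilon(z-y')+\delta_\epsilon(y-z)\,W_zK^\epsilon(z,y')\big]d^2z.
$$

*The case $n\ge3$.* On $\operatorname{supp}v$ we have $|Z^\epsilon|\lesssim|y-y'|^{-1}$ and $|K^\epsilon|\lesssim1+|\log|y-y'||$. Off the diagonal, $Z^\epsilon\to-(W_y+W_{y'})K_t$. Dominated convergence and a cyclic relabelling give
$$
S_n=-\int v(y_2)\cdots v(y_n)\,W_{y_2}\operatorname{tr}\big(K_t(y_n,y_2)K_t(y_2,y_3)\cdots K_t(y_{n-1},y_n)\big).
$$
By (2.1), this equals $\frac1{n-1}dT_{n-1}[Q(v)]$.

*The case $n=2$.* Here $S_2^\epsilon=\int v(y)\operatorname{tr}Z^\epsilon(y,y)$. The part coming from $R_t$ tends to $-\int vW\rho_t=\int Q(v)\rho_t$. The part coming from $\Gamma^\epsilon$ is
$$
-16\operatorname{Re}\iint v(y)\,w(z)\,(\delta_\epsilon\partial\Gamma^\epsilon)(z-y)\,d^2y\,d^2z.
$$
This vanishes by Plancherel's theorem, because $\delta_\epsilon\partial\Gamma^\epsilon$ is odd and the multiplier $v\mapsto w$ is even. This proves (5.3). ∎

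**Proof of Theorem 1.** Fix $x$ and $0<t<T_+$. For $0\le t'<t$ put
$$
F(t')=\tau_{t-t'}\big(v(\cdot+x,t')\big).
$$
Since $v\in C^1_tL^2\cap C_tH^4$, Proposition 5.1 gives $F'=-\frac12\ell_{t-t'}(v(\cdot+x,t'))F$. By Proposition 4.3, $F(t')\to1$ as $t'\uparrow t$. Hence
$$
\tau(x,t)=\exp\Big(\frac12\int_0^t\ell_{t-t'}\big(v(\cdot+x,t')\big)\,dt'\Big)>0.
$$
By (5.1),
$$
-2\Delta\log\tau(\cdot,t)=\int_0^te^{(t-t')P}Q(v(t'))\,dt'.
$$
Duhamel's formula now gives (1.1).

Suppose $T_+<\infty$. The map $x\mapsto v_0(\cdot+x)$ is $C^4$ into $L^2$, with bounded derivatives. So $\tau$ has bounded $x$-derivatives up to order four on $\mathbb R^2\times(0,T_+]$. By Proposition 4.3, $\tau\to1$ uniformly as $t\to0$ or $|x|\to\infty$.

If $\tau(\cdot,T_+)$ had no zero, $\tau$ would therefore have a positive lower bound. Then (1.1) would bound $v$ in $W^{2,\infty}$, and (2.2) would bound it in $H^s$. This is a contradiction.

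It remains to prove the statement about the spectrum. Translate so that $\tau(0,T_+)=0$. Choose $r\geq1$ with $\tau\ge\frac12$ for $|x|\ge r$ and $t\le T_+$. Let $\vartheta$ be smooth, equal to $1$ on $|x|\le r$, and supported in $|x|\le2r$. For small $\delta$ put
$$
\phi_\delta(x)=\vartheta(x)\Big(\log\frac{3r}{\max(|x|,\delta)}\Big)^{1/2}.
$$
Then $\|\phi_\delta\|_2=O(1)$ and $\|\nabla\phi_\delta\|_2^2=O(\log\log\frac1\delta)$.

The distribution $\Delta(\phi_\delta^2)$ is $-2\pi$ times the uniform probability measure on $|x|=\delta$, plus a fixed smooth function supported in $r\le|x|\le2r$. By (1.1),
$$
\int v(t)\phi_\delta^2=4\pi\operatorname*{mean}_{|x|=\delta}\log\tau(x,t)+O(1).
$$
Since $\tau(x,T_+)\le C|x|$, we conclude that
$$
\limsup_{t\uparrow T_+}\int|\nabla\phi_\delta|^2+v(t)\phi_\delta^2\le4\pi\log\delta+O\big(\log\log\tfrac1\delta\big).
$$
The right side tends to $-\infty$ as $\delta\to0$. ∎

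**Proof of Theorem 2(1).** By Lemma 2.1, $-\Delta+v(t)\ge E$ throughout the lifespan. Theorem 1 then gives $T_+=\infty$, and time reversal gives $T_-=-\infty$. ∎

## 6. Proof of Theorem 3

Write $p$ for the given value of $k$, and put $\Phi(k)=\theta(k;-c(p),1)$. At $x=tc(p)$, the function $\tau(x,t)$ is computed from $v_0$ and the kernel $K_t(y-x,y'-x)$. The phase of this kernel is
$$
\theta(k;y-x,t)=t\Phi(k)+\theta(k;y,0).
$$

Substitution shows that $\Phi'(\pm p)=0$. These critical points are simple. For $E=0$ this is clear. For $E\ne0$, the sextic $k^4\Phi'(k)$ would otherwise have the four distinct double roots $\pm p,\pm p^*$.

*Every component $U$ of $\{|k|^2>|E|,\ \operatorname{Re}\Phi<h\}$, $h\in\mathbb R$, is unbounded.* Otherwise, by the minimum principle, $\operatorname{Re}\Phi$ attains its minimum over $\overline U$ at a point $k_0$ with $|k_0|^2=|E|$.

- If $E=0$, then $k_0$ is a local minimum of a nonconstant harmonic polynomial, which is impossible.
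- If $E<0$, then $\operatorname{Re}\Phi$ is invariant under the reflection $k\mapsto k^*$ in the circle. So $k_0$ is again a local minimum in a full neighbourhood.
- If $E>0$, then $\operatorname{Re}\Phi=0$ on the circle. So $h>0$, and $U$ contains a collar of the circle on which $\operatorname{Re}\Phi\ge0$. This is impossible, because $\Phi$ is odd and nonconstant.

Consequently each of the two descending directions at $p$ can be continued, within $\operatorname{Re}\Phi<\operatorname{Re}\Phi(p)$, to a ray $k^3>0$. The same holds at $-p$. We obtain polygonal curves $\gamma_\pm$ through $\pm p$, lying in $|k|^2>|E|$, on which
$$
\operatorname{Re}\big(\Phi(k)-\Phi(\pm p)\big)\le-c|k\mp p|^2(1+|k|).
$$
Since $\Phi$ is odd, $\gamma_+$ and $-\gamma_-$ meet only at $p$, where they cross.

Form the cutoffs of $\gamma_\pm$ at scale $t^{-1/2}$ and multiply them by $e^{\mp t\operatorname{Re}\Phi(p)}$. As in Lemma 4.1, after adjusting a sign we get a frame $(\chi^+,\chi^-)$ with
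$$
|\nabla\chi^\pm(k)\,e^{\theta(k;y-x,t)}|\lesssim t^{1/2}e^{-ct|k\mp p|^2}
$$
for $y\in\operatorname{supp}v_0$ and large $t$.

By (4.1), the double integrals in (3.1) are $O(t^{-1/2})$. For the pairs $(\chi^+,\chi^+)$ and $(\chi^-,\chi^-)$, the single integral is $O(e^{-c't}|y-y'|^{-1/2})$.

The measure $d\chi^+\wedge d\check\chi^-$ has integral $1$, uniformly bounded support, and density $O(te^{-ct|k-p|^2})$. So $\Omega_t(\chi^+,\chi^-)-G_p(y-y')\to0$ uniformly. Skew-symmetry gives the remaining entry. Thus, in Hilbert–Schmidt norm on $\operatorname{supp}v_0$,
$$
K_t(y-x,y'-x)\longrightarrow\begin{pmatrix}G_p(y-y')&0\\0&G_{-p}(y-y')\end{pmatrix}.
$$
Since $G_{-p}$ is the transpose of $G_p$, the traces converge to $2\operatorname{tr}(G_pv_0)^n$. By Lemma 2.2 and the remark following it, $\tau(tc(p),t)\to D(p;v_0)$.

If $D(p;v_0)<0$, then $\tau(x,t)<0$ at some point. This inequality persists for data close to $v_0$ in $L^2$, and by Theorem 1 it forces $T_+\le t$. Finally, $D(-p;v_0(-\cdot))=D(p;v_0)$, so time reversal gives the same conclusion for $T_-$. ∎

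## 7. Blow-up is dense

All potentials in this section are real. Put $g_k(z)=e^{-\operatorname{Re}\theta(k;z,0)}G_k(z)$. Conjugation gives
$$
D(k;v)=\det{}_2\big(I+|v|^{1/2}g_k|v|^{1/2}\operatorname{sgn}v\big).
$$
For $|k|^2>|E|$, estimate (2.8) and the Hardy–Littlewood–Sobolev inequality extend this continuously to $v\in L^{4/3}$. For $v\in C_c^\infty$, it is continuous in $k\ne0$.

**Lemma 7.1.** Let $v$ be smooth with $D(k;v)=0$. Assume either that $v$ has compact support, or that $|k|^2>|E|$ and $v=O(\langle y\rangle^{-2})$. Then there is $h\in C_c^\infty$, supported in the unit disc, such that $D(k;v+\epsilon h)<0$ for all small $\epsilon>0$.

*Proof.* Let $\sigma=e^{-|y|^2}$ in the first case and $\sigma=\langle y\rangle^{-1}$ in the second. The operator $T_v=\sigma g_kv\sigma^{-1}$ is Hilbert–Schmidt and linear in $v$, and $D(k;v)=\det_2(I+T_v)$.

Take real bases $u_1,\dots,u_d$ of $\ker(I+T_v)$ and $\tilde u_1,\dots,\tilde u_d$ of $\ker(I+T_v^{\mathsf T})$. With $\theta=\theta(k;\cdot,0)$, put
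$$
\phi_i=e^{\operatorname{Re}\theta}\sigma^{-1}u_i,\qquad\tilde\phi_j=e^{-\operatorname{Re}\theta}g_k^{\mathsf T}(\sigma\tilde u_j).
$$
Each family consists of linearly independent solutions of $(L_0+v)\phi=0$. A Schur complement reduction to the kernel and cokernel gives
$$
D(k;v+\epsilon h)=C\epsilon^d\det\Big(\int h\phi_i\tilde\phi_j\Big)+O(\epsilon^{d+1}),
$$
where $C\ne0$ is real and independent of $h$.

By unique continuation, both families are linearly independent on every open set. Hence $\det(\phi_i(y_n))$ and $\det(\tilde\phi_j(y_n))$ are both nonzero for a dense open set of tuples $(y_1,\dots,y_d)$. Choose such a tuple in the unit disc.

For $h=\sum h_n\delta_{y_n}$, the determinant above equals
$$
h_1\cdots h_d\,\det(\phi_i(y_n))\det(\tilde\phi_j(y_n)).
$$
Choose the $h_n$ so that this has the sign of $-C$, and mollify. ∎

### Nonpositive energy

**Lemma 7.2.** Let $E\le0$ and $v\in C_c^\infty$. Suppose that $D(k;v)\ne0$ for all $k\ne0$ with $|k|^2\ge|E|$. If $E=0$, suppose also that $\det_2(I+\Gamma v)\ne0$. Then $-\Delta+v\ge E$.

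*Proof.* Work with continuous functions on an arbitrarily large closed disc containing $\operatorname{supp}v$. It suffices to find there a real solution $\psi$ of $(L_0+v)\psi=0$ without zeros. Indeed, then $\int f(L_0+v)f=\int\psi^2|\nabla(f/\psi)|^2$ for real test functions $f$.

Let $\psi(\cdot,k)=(I+G_kv)^{-1}e^{\theta(k;\cdot,0)}$. Since $G_k$ is real, (2.6) gives
$$
\partial_{\bar k}\psi=r(k)\bar\psi,\qquad r(k)=\frac1{4\pi\bar k}\int e^{-\overline{\theta(k;y,0)}}\,v\psi\,dy.
$$
Fix $y$ and put $\mu(k)=e^{-\theta(k;y,0)}\psi(y,k)$. Then $|\bar\partial\mu|\le|r||\mu|$, and $\mu\to1$ as $k\to\infty$ by (2.8).

We use the similarity principle. On a bounded region, $\mu=e^\kappa H$, where $H$ is holomorphic and $\kappa$ is the Cauchy transform of $\bar\partial\mu/\mu$. This quotient is defined to be zero where $\mu=0$.

*The case $E<0$.* On $|k|^2=|E|$, both $\psi$ and $\mu$ are real. Extend $\mu$ from the exterior of this circle by $\mu(k^*)=\overline{\mu(k)}$. The extension is locally Lipschitz on $\mathbb C\setminus\{0\}$, satisfies $|\bar\partial\mu|\lesssim|\mu|$ locally, and tends to $1$ at $0$ and $\infty$. By the argument principle on large annuli, it has no zeros. So $\psi(\cdot,k)$, for any $k$ on the circle, is the required solution.

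*The case $E=0$.* Put
$$
\psi_0=(I+\Gamma v)^{-1}1,\qquad m=\int v\psi_0,\qquad\lambda=c_0-\tfrac1{2\pi}\log|k|.
$$
As $k\to0$ we have $G_k=\Gamma+\lambda+O(|k|)$. The formula for a rank-one perturbation of an inverse gives
$$
\psi(\cdot,k)=\frac{\psi_0}{1+\lambda m}+O(\lambda^2|k|).
$$
Thus $r(k)=o(|k|^{-1})$, whether or not $m=0$. On any fixed disc about $0$, it follows that $\kappa(k)=o(\log\frac1{|k|})$.

Suppose $\psi_0(y)=0$. Then $\mu=O(|k|^{1/2})$, so $H$ extends holomorphically with $H(0)=0$. Hence $\mu$ has positive winding number on large circles, contradicting $\mu\to1$. So $\psi_0$ is the required solution. ∎

### Positive energy

**Lemma 7.3.** Let $E>0$. There are $h\in C_c^\infty$ of arbitrarily small $H^s$ norm such that $D(k;h)<0$ for some $k>\sqrt E$.

*Proof.* We use a wide Grinevich–Zakharov lump [6] and verify what we need directly. For $k>\sqrt E$ we have $\theta(k;y,0)=ay_1+iby_2$, where
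$$
a=\tfrac12(k-E/k),\qquad b=\tfrac12(k+E/k),\qquad b^2-a^2=E.
$$
Put
$$
F=b^2y_1^2+a^2y_2^2+\frac{E(a^2+b^2)}{4a^2b^2},\qquad f=e^{ay_1+iby_2}\Big(by_1-iay_2-\frac E{2ab}\Big),
$$
and $v_a=-2\Delta\log F$. Expansion gives
$$
F(\Delta+E)f-2\nabla F\cdot\nabla f+f\Delta F=0,
$$
which is equivalent to $(L_0+v_a)(f/F)=0$.

We have $v_a=O(\langle y\rangle^{-2})$ and $u:=e^{-ay_1}f/F=O(\langle y\rangle^{-1})$. The function $U=u+g_k*(v_au)$ tends to zero at infinity and solves
$$
(\Delta+2a\partial_1+b^2)U=0.
$$
The symbol of this operator vanishes only at $(0,\pm b)$. So $U$ is an exponential polynomial with real frequencies that tends to zero, and hence $U=0$. Thus $\langle y\rangle^{-1}u\in\ker(I+T_{v_a})$, in the notation of Lemma 7.1, and $D(k;v_a)=0$.

The function $F$ is a multiple of $1+\alpha_1^2y_1^2+\alpha_2^2y_2^2$, with $\alpha_1\asymp a$ and $\alpha_2\asymp a^2$ as $a\to0$. Therefore
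$$
\|v_a\|_{H^s}\lesssim\alpha_1^2(\alpha_1\alpha_2)^{-1/2}\lesssim a^{1/2}.
$$
Fix a small $a$ and apply Lemma 7.1 to make $D$ negative. Then cut off far away, using the continuity of $D$ on $L^{4/3}$. ∎

**Proof of Theorem 2(2)–(4).** Let $\mathcal B_E$ be the interior of the set of data with both $T_\pm$ finite. By part 1, it is disjoint from $\mathcal P_E$. By Theorem 3, it contains every $v\in C_c^\infty$ with $D(k;v)<0$ for some $|k|^2>|E|$. Since $\mathcal P_E$ is closed, it suffices to approximate each $v\in C_c^\infty\setminus\mathcal P_E$ by such data.

Let $E\le0$. If $E=0$, first multiply $v$ by a number close to $1$ so that $\det_2(I+\Gamma v)\ne0$. This is possible because the determinant is a nonzero entire function of that number. Lemma 7.2 now provides a zero of $D(\cdot\,;v)$ with $|k|^2\ge|E|$. Lemma 7.1 makes $D$ negative there by a perturbation that is small in $C_c^\infty$. If $k$ lies on the circle $|k|^2=|E|$, move it slightly outward. This proves part 4, and part 2 for $E\le0$.

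Let $E>0$, and take $h$ and $k$ from Lemma 7.3. If $D(k;v)<0$, there is nothing to prove. If $D(k;v)=0$, use Lemma 7.1. If $D(k;v)>0$, then
$$
D\big(k;v+h(\cdot-X)\big)\to D(k;v)D(k;h)<0\qquad(|X|\to\infty),
$$
because by (2.8) the off-diagonal blocks have Hilbert–Schmidt norm $O(|X|^{-1/2})$. This proves parts 2 and 3 for $E>0$.

It remains to show that $\mathcal P_0$ has empty interior. Fix $q\in C_c^\infty$ such that the form of $-\Delta+q$ is negative on some compactly supported function. Given $v\in C_c^\infty$, add $\lambda^2q(\lambda(\cdot-X))$, whose $H^s$ norm is $O(\lambda)$ for small $\lambda$. For large $|X|$, the rescaled and translated test function shows that the sum is not in $\mathcal P_0$. ∎

## 8. Proof of Theorem 4

Let $E=0$ and $m=\int q<0$. By Proposition 4.3, $\tau\to1$ as $\varepsilon\to0$, uniformly for $t\le1$.

For $t\ge1$, put $X=-t^{-1/3}x$ and $p=p(X)$. By (3.4), $\tau(x,t)$ is computed from $\varepsilon q$ and the kernel
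$$
\mathcal K(y,y')=K_1(X+t^{-1/3}y,\ X+t^{-1/3}y'),\qquad y,y'\in\operatorname{supp}q.
$$
We claim that in suitable frames, uniformly in $x$ and $t\geq1$,
$$
\mathcal K=\lambda I+O\big(1+|y-y'|^{-1/2}\big),\qquad\lambda=\frac1{2\pi}\log_+\frac{t^{1/3}}{|p|}. \tag{8.1}
$$

If $|p|\ge t^{1/3}$, this is (4.5) in the moving frame.

If $|p|<t^{1/3}$, both arguments of $K_1$ lie within $O(1/|p|)$ of $X$. So (4.2) holds in the single frame $\chi_p^\pm$, and the double integrals in (3.1) are $O(1)$. In the single integrals, with $z=t^{-1/3}(y-y')$, formula (2.7) gives
$$
G_k(z)=-\tfrac1{2\pi}\log|pz|+O(e^{C|k|/|p|}).
$$
By (4.2), the error integrates to $O(1)$. This proves (8.1).

Fix $\sigma>0$ and let $1\le t\le e^{\sigma/\varepsilon}$. Since $0\le\lambda\le\frac1{6\pi}\log t$, the product $\varepsilon\lambda$ is bounded. By (8.1), $\mathcal K\varepsilon q$ differs by $O(\varepsilon)$ in Hilbert–Schmidt norm from two copies of a rank-one operator of trace $\varepsilon\lambda m$. Lemma 2.2 and the remark following it give
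$$
\tau(x,t)=(1+\varepsilon\lambda m)\,e^{-\varepsilon\lambda m}+o(1),
$$
uniformly in $x$ and in this range of $t$.

If $\sigma<6\pi/|m|$, then for small $\varepsilon$ the function $\tau$ is positive for all $x$ and all $t\le e^{\sigma/\varepsilon}$. By Theorem 1, $T_+>e^{\sigma/\varepsilon}$.

If $\sigma>6\pi/|m|$, take $x=0$. There $p=r_*$, so $\lambda=\frac1{6\pi}\log t+O(1)$. Hence $\tau(0,e^{\sigma/\varepsilon})<0$ for small $\varepsilon$, and $T_+\le e^{\sigma/\varepsilon}$. ∎
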